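\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Cas}{\mathcal C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The Decomposition of Global Invariants\\ of Contact and Almost CR Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of the Deser--Schwimmer conjecture for strictly
pseudoconvex, partially integrable almost CR manifolds of every dimension.
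A natural scalar whose integral does not depend on the contact form is the
sum of a local CR invariant and a divergence. If the integral does not
depend on the almost CR structure either, the scalar is a divergence; thus
no nonzero invariant of contact manifolds is the integral of such a scalar.
The proof lifts the leading term of the integral to complex projective
space, where a Casimir operator reduces the problem to the homology of a
small complex of invariant currents.

\smallskip\noindent
{\it Key words:} global invariants; Deser--Schwimmer conjecture; CR geometry;
contact manifolds; $Q$-curvature.
\quad {\it MSC:} 32V05; 53A55; 53D10.
\end{abstract}

\section{Introduction}

Deser and Schwimmer \cite{DS} predicted, and Alexakis \cite{A,A1} proved,
that a Riemannian scalar with conformally invariant integral is built from
three ingredients: a pointwise conformal invariant, a divergence and the
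Pfaffian. Here we solve the corresponding problem on contact manifolds, in
which rescaling the metric is replaced by rescaling the contact form.

Let $(M^{2n+1},H)$, $n\ge1$, be a cooriented contact manifold. By an
{\it almost CR structure} we mean a complex structure $J$ on $H$ such that
$d\theta(\cdot,J\cdot)$ is symmetric and positive definite for positive
contact forms $\theta$. These are the strictly pseudoconvex, partially
integrable structures. Every such contact manifold carries them, and they
are the conformal infinities of asymptotically complex hyperbolic metrics.
A pair $(J,\theta)$ has a canonical connection. We consider {\it natural
scalars} $P(J,\theta)$, such as the linear combinations of complete
contractions of the curvature, the torsion, the Nijenhuis tensor and their
covariant derivatives; see Definition~\ref{natural}. The scalar $P$ has
{\it weight} $w$ if $P(J,c^2\theta)=c^{-w}P(J,\theta)$ for constants $c>0$.
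It is a {\it local CR invariant} if this holds for all positive functions
$c$. We write
\[
N=2n+2,\qquad dV_\theta=\theta\wedge(d\theta)^n,
\]
and take divergences with respect to $dV_\theta$.

\begin{theorem}\label{main}
Let $P$ be a natural scalar of weight $N$. Suppose that on every closed
almost CR manifold of dimension $2n+1$ the integral
$\int_MP(J,\theta)\,dV_\theta$ is independent of $\theta$. Then
\begin{equation}\label{decomposition}
P(J,\theta)=W(J,\theta)+\dv V(J,\theta),
\end{equation}
where $W$ is a local CR invariant of weight $N$ and $V$ is a natural
horizontal vector field.
\end{theorem}

\begin{theorem}\label{contact}
If the integral is independent of both $\theta$ and $J$, then $P=\dv V$ for
a natural horizontal vector field $V$. In particular, the integral is zero.
\end{theorem}

\noindent{\bf Remark.} We give an application of each theorem.
Matsumoto \cite{M1} extended the CR $Q$-curvature of Fefferman and Hirachi
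to almost CR manifolds. It is a natural scalar of weight $N$ whose integral
is independent of $\theta$, and it plays the role of the holographic Weyl
anomaly. By Theorem~\ref{main}, it is a local CR invariant plus a divergence
in every dimension.

Rumin and Seshadri \cite{RS} showed that the heat coefficient $\kappa(0)$,
which governs the scaling of their contact analytic torsion, is a contact
invariant and is the integral of a natural scalar of weight $N$. They proved
that it vanishes in dimension three and left the higher dimensions open. By
Theorem~\ref{contact}, $\kappa(0)=0$ on every closed contact manifold.

\head{Global invariants in CR geometry.}
The study of local CR invariants goes back to Fefferman's program for the
Bergman and Szeg\H o kernels \cite{F,BEG}. The integrated problem has so far
been considered for integrable structures. Alexakis and Hirachi \cite{AH}
solved its K\"ahler analogue, and deduced that the $Q$-curvature of a
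Sasakian manifold is a divergence. Hirachi \cite{H} proposed a decomposition
for integrals that are invariant among pseudo-Einstein contact forms, and
proved it in dimension three. That proposal fails in higher dimensions
(see \cite{CT}), and Marugame \cite{Ma} classified these secondary invariants
in dimension five. We know of no earlier decomposition theorem for almost
CR manifolds of dimension at least five.

Our hypothesis concerns all almost CR structures, the full class of
parabolic geometries modelled on the CR sphere. For $n\ge2$ we make no claim
about integrals that are invariant only on integrable structures.

\head{Local formulas and cohomological methods.}
Theorem~\ref{contact} is the contact version of Gilkey's theorem \cite{G} on
metric-independent curvature integrals; for dimension three see
\cite{BHR,RS}. It is the easier of our two results. Its proof uses the
descent argument of local BRST cohomology \cite{BDK}, which Boulanger
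\cite{Bo} applied to Weyl anomalies, together with a weight count of
Gelfand--Fuks type \cite{Fu}.

Theorem~\ref{main} also requires the construction of local invariants.
Alexakis obtains them from the Fefferman--Graham ambient metric; the
quadratic ones come from an explicit computation in \cite{A1}. The ambient
K\"ahler metric of CR geometry is not available when $J$ is not integrable.
We use only the flat ambient space $\mathbb{CP}^{n+1}$, together with its
full projective symmetry algebra, which is larger than that of the sphere.
The resulting Proposition~\ref{projective} is the main new ingredient.
The other tools are known: a normalization in the manner of Chern and Moser
\cite{CM}, the Bernstein--Gelfand--Gelfand (BGG) operators \cite{CSS,CD},
and splitting by infinitesimal character, as in the translation principle
\cite{ER}.

\head{The setting.}
Let $X=\C^{n+1}\subset\mathbb{CP}^{n+1}$ have coordinates $(z,\zeta)$, and put
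$\rho=\operatorname{Im}\zeta-|z|^2$. The Heisenberg group $\HH=\{\rho=0\}$
carries its standard left-invariant structure $(J_0,\theta_0)$, with volume
form $dV_0$. We identify $X$ with $\HH\times\R_\rho$.

A formal tensor at $0$ has weight $j$ if pull-back by
$(z,\zeta)\mapsto(sz,s^2\zeta)$ multiplies it by $s^j$. A linear functional
on the tensors of weight $j$ is also assigned weight $j$. The projective
vector fields tangent to $\HH$ form the Lie algebra
$\g=\mathfrak{su}(n+1,1)=\g_{-2}\oplus\dots\oplus\g_2$, graded by weight.
The subalgebra $\n=\g_{-2}\oplus\g_{-1}$ consists of the infinitesimal left
translations. We put $B=U(n)\ltimes\exp(\g_1\oplus\g_2)$.

Every pair $(J,\theta)$ on $\HH$ has the form $(J_h,e^\phi\theta_0)$. Here
the $(1,0)$-bundle of $J_h$ is the graph of a map
$h:T^{1,0}\HH\to T^{0,1}\HH$, symmetric with respect to $d\theta_0$. Local
CR automorphisms of $\HH$ act linearly on $h$. We write $u=(h,\phi)$, and
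express $h$ in a left-invariant frame. By Darboux's theorem, every point of
every $(M,J,\theta)$ is the origin of a contact chart in which $u(0)=0$.
We call such a chart {\it adapted}.

\begin{definition}\label{natural}
A {\it natural scalar} of weight $w>0$ is a real polynomial of weight $w$
in the Taylor coefficients of $u$ at $0$, whose value is the same in all
adapted charts at a given point. A {\it natural horizontal vector field}
is defined in the same way by a polynomial with values in $H_0=\C^n$.
Such an object has {\it order at least $k$} if its polynomial contains no
monomial of degree less than $k$.
\end{definition}

In a fixed chart, we obtain an adapted chart at $x$ by composing with a
left translation, a dilation and a linear symplectic map. The last two
depend analytically on $u(x)$. So if $P$ has order at least $k$, then
\begin{equation}\label{leading}
P(J_{th},e^{t\phi}\theta_0)=t^kP_k(u)+O(t^{k+1}),
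\end{equation}
where $P_k$ is the left-invariant differential polynomial determined by the
monomials of degree $k$. We use the same symbol for its polarization.
The theorems follow from two lemmas.

\begin{lemma}\label{null}
Let $P$ have weight $N$ and order at least $k\ge1$. Suppose that
$\int_\HH P_k(u)\,dV_0=0$ for all compactly supported $u$. Then there is a
natural horizontal vector field $V$ of weight $N-1$ such that $P-\dv V$ has
order at least $k+1$.
\end{lemma}

\begin{lemma}\label{local}
Let $P$ satisfy the hypothesis of Theorem~\ref{main} and have order at least
$k\ge1$. Then there is a local CR invariant $W$, of weight $N$ and order at
least $k$, such that $\int_\HH W_k(u)\,dV_0=\int_\HH P_k(u)\,dV_0$ for all
compactly supported $u$.
\end{lemma}

\begin{proof}[Derivation of the theorems]
For compactly supported $u$, let $S(h,\phi)=\int_\HH P\,dV_\theta$. Regard
$\HH$ as the sphere minus a point, and choose a contact form on the sphere
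that equals $\theta_0$ near the support of $u$. Since $P(J_0,\theta_0)=0$,
the number $S(h,\phi)$ is the change in the integral over the sphere
produced by $u$.

In the case of Theorem~\ref{contact} we therefore have $S=0$, and
Lemma~\ref{null} raises the order of $P$. In the case of
Theorem~\ref{main} we have
\begin{equation}\label{scale}
S(h,\phi)=S(h,0),
\end{equation}
and we apply Lemma~\ref{local} to $P$ and then Lemma~\ref{null} to $P-W$.
In both cases the remainder satisfies the original hypothesis, so the step
can be repeated. A scalar of weight $N$ and order at least $N+1$ is zero.
\end{proof}

Section~\ref{s2} proves Lemma~\ref{null}. Section~\ref{s3} contains the
argument on projective space, and Section~\ref{s4} uses it to prove
Lemma~\ref{local}.

\section{Proof of Lemma \ref{null}}\label{s2}

For a contact vector field $v$ on $\HH$, let $Dv$ be the first variation of
$h$ when the flat structure is pulled back by the flow of $v$. Let $D'v$ be
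the first variation of $u=(h,\phi)$. These operators preserve weights and
commute with $\n$, and $D$ commutes with all of $\g$. On formal contact
fields we have, by \cite{CM},
\[
\ker D=\g,\qquad \ker D'=\mathfrak a:=\n\oplus\mathfrak u(n).
\]
The time $t$ flow of $v$ changes $tu$ into $t(u+D'v)+O(t^2)$. Hence
\eqref{leading} and naturality give
\begin{equation}\label{gauge}
P_k(u+D'v)=P_k(u).
\end{equation}
Every constant $u$ is of the form $D'v$ with $v$ of weight $0$.

\head{A normal form.}
We first give a procedure for turning leading terms into natural objects.
It will be used in two cases:
\begin{enumerate}
\item[(i)] the field is $u$, the operator is $D'$, and the group is $U(n)$;
\item[(ii)] the field is $h$, the operator is $D$, and the group is $B$.
\end{enumerate}
In either case let $\mathcal V$ be the space of formal fields vanishing at
$0$, modulo terms of weight at least $N$. Let $\mathcal V'\subset\mathcal V$
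be the image of the operator on contact fields of positive weight.

\begin{lemma}\label{normal}
Suppose that $\mathcal V'$ has a graded complement $\Sigma$ in $\mathcal V$
which is invariant under the group. Let $\ell$ be an invariant real
polynomial on $\mathcal V/\mathcal V'$, of degree $k$ and weight $w$.
Then there is a natural scalar $W$, of weight $w$ and order at least $k$,
with $W_k=\ell$. In case {\rm(ii)}, $W$ is a local CR invariant. In case
{\rm(i)}, equivariant $\C^n$-valued polynomials give natural horizontal
vector fields in the same way.
\end{lemma}

\begin{proof}
We use the notation of (ii); case (i) is identical. Let $\mathcal K$ be the
group of formal contact transformations $\exp v$, where $v$ has only terms
of positive weight. It acts on $\mathcal V$ by pull-back of structures.
If the lowest term of $v$ is $v_j$, then
\begin{equation}\label{action}
(\exp v)^*h=h+Dv_j+(\text{terms of weight}>j).
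\end{equation}
For $j=1,\dots,N-1$ in turn, choose $v_j$ linearly in the current component
$h_j$ so that $h_j+Dv_j\in\Sigma$, and apply $\exp v_j$. This defines a
weight-preserving polynomial map $\nu:\mathcal V\to\Sigma$ that preserves
$\mathcal K$-orbits. Its linear part is the projection along $\mathcal V'$.

Suppose that $(\exp v)^*\sigma=\sigma'$ with $\sigma,\sigma'\in\Sigma$, and
that the lowest term $v_j$ has $j<N$. By \eqref{action}, $Dv_j$ lies in
$\Sigma\cap\mathcal V'=0$. Thus $\exp v_j\in B$; in case (i), $v_j=0$.
Composing with $\exp(-v_j)$ keeps $\sigma'$ in $\Sigma$ and raises $j$.
It follows that $\sigma$ and $\sigma'$ lie in one orbit of the group.

The Taylor series of a transition between adapted charts lies in
$U(n)\ltimes\mathcal K$. So $W=\ell\circ\nu$ is independent of the adapted
chart. In case (ii) it does not involve $\phi$, and is therefore a local CR
invariant.
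\end{proof}

\head{Proof of Lemma \ref{null}.}
Let $F^0$ and $F^1$ be the graded duals of the spaces of formal fields $u$
and of formal contact fields, and let $F^2=\mathfrak a^*$. We view elements
of $F^0$ and $F^1$ as left-invariant linear differential operators, acting
on $u$ and on the contact Hamiltonian respectively. The algebra $\n$ acts
on them by total differentiation, and both are free $U(\n)$-modules.
Dualizing $D'$ gives an exact sequence
\[
0\to R\to F^0\to F^1\to F^2\to0,
\]
where $R$ is the annihilator of the image of $D'$. Its $k$th tensor power is
an exact sequence
\[
0\to R^{\otimes k}\to K^0\to K^1\to\dots\to K^{2k}\to0,\qquad
K^0=(F^0)^{\otimes k},\quad K^{2k}=(\mathfrak a^*)^{\otimes k}.
\]
For $i<2k$ each summand of $K^i$ has a free tensor factor, so $K^i$ is free.
Dimension shifting now gives a weight-preserving isomorphism
\begin{equation}\label{shift}
\ker\bigl(R^{\otimes k}/\n R^{\otimes k}\to K^0/\n K^0\bigr)
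\cong H_{2k}\bigl(\n,(\mathfrak a^*)^{\otimes k}\bigr).
\end{equation}
The weights of $\mathfrak a^*$ are nonpositive. In a chain, a factor from
$\g_{-j}$ contributes weight $j$. So $\bigwedge^i\n$ reaches weight $N$ only
for $i=2n+1$, which is odd. Hence the right side of \eqref{shift} vanishes
in weight $N$.

By \eqref{gauge}, $P_k\in R^{\otimes k}$. A left-invariant multilinear
differential expression with zero integral is a total derivative, as one
sees by moving all derivatives off its first argument. Thus $P_k\in\n K^0$,
and so $P_k\in\n R^{\otimes k}$. Since $\g_{-1}$ generates $\n$, we obtain
\[
P_k(u)=\sum_{a=1}^{2n}Y_a\,\ell^a(u,\dots,u).
\]
Here $Y_a$ is the standard left-invariant horizontal frame, and
$\ell^a\in R^{\otimes k}$ has weight $N-1$. After averaging over $U(n)$, the
vector $(\ell^a)$ is equivariant. An invariant complement $\Sigma$ exists
in case (i) because $U(n)$ is compact. Lemma~\ref{normal} gives $V$ with
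leading term $(\ell^a)$, and then $(\dv V)_k=P_k$. \qed

\section{Invariant functionals on projective space}\label{s3}

\head{Brief discussion.}
We show that an invariant integral of a gauge invariant expression in
$1$-forms has a gauge invariant integrand which is itself equivariant.
For the composition of such an integral with the projective Casimir
operator, Cartan's formula supplies the integrand. The part on which the
Casimir operator vanishes involves only wedge products, and is handled by
homological algebra.

\head{Rigorous discussion.}
All coefficients in this section are complex. Let $\Omega^j$ be the space
of smooth $j$-forms on $X$ with values in $\g_\C$. An element $e\in\g$ acts
on it by $e\cdot A=\Lie_eA+[e,A]$. A {\it layer} is a current on $X$ that is
a finite sum of terms $\delta^{(m)}(\rho)\,\omega$, with $\omega$ a smooth
form. A {\it Lagrangian} is a finite sum
\begin{equation}\label{lagrangian}
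L(A_1,\dots,A_k)=\sum_mL_m(A_1,\dots,A_k)\,\delta^{(m)}(\rho)\,d\rho\wedge dV_0,
\qquad A_i\in\Omega^1,
\end{equation}
where each $L_m$ is a $k$-linear differential operator on $X$ followed by
restriction to $\HH$. It is {\it gauge invariant} if it vanishes on every
open set on which one argument is closed. It is {\it equivariant} if it
commutes with $\g$. The functional $T=\int_XL$ is defined when one argument
has compact support. It is {\it invariant} if
$\sum_iT(\dots,e\cdot A_i,\dots)=0$ for all $e\in\g$.

\begin{proposition}\label{projective}
Let $k\ge2$, and let $T$ be the integral of a gauge invariant Lagrangian.
If $T$ is invariant, then it is the integral of a Lagrangian that is both
gauge invariant and equivariant.
\end{proposition}

We call a functional {\it good} if it has the property in the conclusion.
We regard $A_1\otimes\dots\otimes A_k$ as a form on $X^k$ of degree one in
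each factor. Lagrangians extend to all forms $\xi$ of this type, and depend
on a finite jet of $\xi$ along the diagonal.

\head{First step: the Casimir operator.}
Write $x=(x_1,\dots,x_{n+1})=(z,\zeta)$ and $\mathcal E=\sum x_i\partial_i$.
The holomorphic vector fields
\[
e_{0i}=\partial_i,\qquad e_{ij}=x_i\partial_j,\qquad
e_{00}=-\mathcal E,\qquad e_{i0}=-x_i\mathcal E
\]
give the projective action of $\mathfrak{gl}(n+2,\C)$. Let them act
diagonally on $X^k$, and trivially on the coefficients $\g_\C^{\otimes k}$.
Put
\[
\Cas=\sum_{a,b}\bigl(\Lie_{e_{ab}}\Lie_{e_{ba}}
+\Lie_{\bar e_{ab}}\Lie_{\bar e_{ba}}\bigr)=:\sum_e\Lie_e\Lie_{e^*}.
\]
The tensor $\sum e\otimes e^*$ is $\g$-invariant, so $\Cas$ commutes with
$\g$. It also commutes with the exterior derivative $d_i$ in each factor.

We claim that $T\circ\Cas$ is good. Define Lagrangians $L^i$ by
\[
\int_Xf\,L^i(A_1,\dots,A_k)=T(A_1,\dots,fA_i,\dots,A_k),\qquad f\in C_c^\infty(X).
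\]
Each $L^i$ is equivariant, has integral $T$, and vanishes where some $A_j$
with $j\ne i$ is closed. Let $\iota^i_e$ denote contraction with $e$ in the
$i$th factor. Since $T$ vanishes on closed arguments, Cartan's formula gives
\[
T(\Cas\xi)=\int_X\sum_{e,i}L^i\bigl(\iota^i_e\,d_i\,\Lie_{e^*}\xi\bigr).
\]
The integrand is equivariant. If $\xi$ is closed in the $j$th factor, then
the term $i=j$ is killed by $d_j$ and the other terms are killed by $L^i$.
This proves the claim.

It follows that $T\circ\Cas^p$ is good for all $p\ge1$. So it suffices to
show that
\[
T'=T\circ q(\Cas)
\]
is good for one polynomial $q$ with $q(0)=1$. Note that $T'$ also satisfies
the hypotheses of the proposition.

\head{Second step: reduction to wedge products.}
We first compute $\Cas$ on a covariant tensor field on $X$ with $s$
holomorphic indices. By translation invariance it is enough to work at $0$.
The fields $e_{i0}$ vanish there to second order, and
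$\sum_i[e_{0i},e_{i0}]=-(n+2)\mathcal E$. Thus the holomorphic half of $\Cas$
acts at $0$ as $\mathcal E^2-(n+2)\mathcal E+\sum e_{ij}e_{ji}$, which equals
\begin{equation}\label{positive}
s^2-(n+2)s+(n+1)s+\sum_{a\ne b}\tau_{ab}=\sum_{a\ne b}(1+\tau_{ab}).
\end{equation}
Here $\tau_{ab}$ exchanges the $a$th and $b$th holomorphic indices. The
other half acts in the same way on the antiholomorphic indices. So $\Cas$
acts on covariant tensors by a nonnegative self-adjoint endomorphism. Its
kernel consists of the tensors that alternate in each of the two sets of
indices, that is, of the differential forms.

Let $\Lambda$ be the exterior algebra on $\partial$ and $\bar\partial$. Let
$\mathsf M$ be the free bigraded $\Lambda$-module on generators $a'$, $a''$
of bidegrees $(1,0)$, $(0,1)$. Substituting $a'=A^{1,0}$ and $a''=A^{0,1}$
assigns a form $\mu(A)$ to each $\mu\in\mathsf M$. For
$\mu=\mu_1\otimes\dots\otimes\mu_k$, put
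\[
\mu(A_1\otimes\dots\otimes A_k)=\mu_1(A_1)\wedge\dots\wedge\mu_k(A_k).
\]
This is a form on $X$ with values in $\g_\C^{\otimes k}$. The maps
$\xi\mapsto\mu(\xi)$ commute with $\g$ and with $\Cas$. With the Leibniz
rule, $\mathsf M^{\otimes k}$ is a free $\Lambda$-module. A basis
$\mathcal B$ is given by the monomials with no derivative in the first
factor.

Expand $\xi$ in the differences between the last $k-1$ points of $X^k$ and
the first. Each Taylor coefficient is a tensor on $X$, symmetric in the
derivative indices that belong to one factor. Its alternation is zero unless
each factor carries at most one holomorphic and one antiholomorphic
derivative. The remaining alternations are, up to nonzero constants, exactly
the forms $\mu(\xi)$ with $\mu\in\mathcal B$. In particular, the map
\[
\kappa:\xi\mapsto(\mu(\xi))_{\mu\in\mathcal B}
\]
has a right inverse, obtained by prescribing these Taylor coefficients.

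Suppose that $\xi$ vanishes to order $r$ on the diagonal. Its coefficients
of order $r$ transform as tensors, so $\Cas$ acts on them by the
endomorphism found above. Choose $q_r$ with $q_r(0)=1$ that vanishes at all
nonzero eigenvalues of this endomorphism. If $\kappa\xi=0$, then
$q_r(\Cas)\xi$ lies in $\ker\kappa$ and vanishes to order $r+1$.

Take $q=q_0q_1\cdots q_r$, where $r$ is the differential order of $T$.
Then $T'$ vanishes on $\ker\kappa$. Using the right inverse of $\kappa$, we
obtain
\begin{equation}\label{wedge}
T'(\xi)=\sum_{\mu\in\mathcal B}\langle E_\mu,\mu(\xi)\rangle
\end{equation}
for unique layers $E_\mu$ with values in $(\g_\C^*)^{\otimes k}$. By
uniqueness, these layers are $\g$-invariant.

\head{Third step: descent.}
Let $\mathsf E$ be the space of all invariant layers with values in
$(\g_\C^*)^{\otimes k}$. It is a right $\Lambda$-module by composition.
A layer that acts on $(a,b)$-forms is given bidegree $(-a,-b)$. Formula
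\eqref{wedge} represents $T'$ by an element of bidegree $(0,0)$ in
$\mathsf E\otimes_\Lambda\mathsf M^{\otimes k}$.

Let $\mathsf M_0$ be the free $\Lambda$-module on one generator $\lambda$.
The substitution $A=d\lambda$ sends $a'$ to $\partial\lambda$ and $a''$ to
$\bar\partial\lambda$. It gives an exact sequence
\[
0\to\mathsf Z\to\mathsf M\to\mathsf M_0\to\C\to0 .
\]
As in Section~\ref{s2}, the $k$th tensor power is an exact sequence
\begin{equation}\label{resolution}
0\to\mathsf Z^{\otimes k}\to\mathsf K^0\to\dots\to\mathsf K^{2k-1}\to\C\to0,
\qquad\mathsf K^0=\mathsf M^{\otimes k},
\end{equation}
in which all the $\mathsf K^i$ are free.

The components of the image of $T'$ in $\mathsf E\otimes_\Lambda\mathsf K^1$
represent the functionals $T'(\dots,d\lambda,\dots)$, which vanish. The
uniqueness in \eqref{wedge} holds, with the same proof, when one argument
is a function. So $T'$ is a cycle. Elements coming from
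$\mathsf E\otimes_\Lambda\mathsf Z^{\otimes k}$ are good, since
$E\wedge\mu(\xi)$ is gauge invariant and equivariant for $E\in\mathsf E$ and
$\mu\in\mathsf Z^{\otimes k}$. By \eqref{resolution}, the cycles modulo these
elements form the space
\[
\mathcal O_k=\operatorname{Tor}^\Lambda_{2k-1}(\mathsf E,\C)_{(0,0)}.
\]

The minimal resolution of $\C$ has generators $y_{a,b}$, $a,b\ge0$, of
homological degree $a+b$ and bidegree $(a,b)$. Its differential is
$y_{a,b}\mapsto\partial y_{a-1,b}+\bar\partial y_{a,b-1}$. Hence
$\mathcal O_k$ is the homology of $(\mathsf E,d)$ at the currents of
dimension $2k-1$.

\head{Fourth step: invariant currents.}
Decompose $(\g_\C^*)^{\otimes k}$ into irreducible $\g$-modules, and let
$f_a$, $f^a$ be dual bases of $\g$. On invariant layers with values in a
nontrivial summand, $\sum\Lie_{f_a}\Lie_{f^a}$ equals the nonzero Casimir
eigenvalue of that summand. This operator is null-homotopic by
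$\sum\iota_{f_a}\Lie_{f^a}$, which preserves invariant layers. So only the
trivial summands contribute to $\mathcal O_k$.

Let $E$ be a nonzero closed invariant scalar layer of odd dimension, and
hence of odd degree $2j+1$. Let $\delta^{(m)}(\rho)\,\omega$ be its most
singular term. Translation invariance gives $\omega(0)\ne0$. Invariance
under $U(n)$ gives
\[
\omega(0)=(a\,d\zeta+b\,d\bar\zeta)\wedge\eta^j,\qquad
\eta=\sum dz_\alpha\wedge d\bar z_\alpha,\quad j\le n .
\]
The fields of $\g_1\otimes\C$ vanish at $0$, and multiply $\rho$ by functions
that vanish at $0$. Their linear parts span the fields
$\zeta\,\partial/\partial z_\alpha$ and
$\bar\zeta\,\partial/\partial\bar z_\alpha$, which must therefore annihilate
$\omega(0)$. The first of these gives
\[
jb\;d\bar\zeta\wedge d\zeta\wedge d\bar z_\alpha\wedge\eta^{j-1}=0 .
\]
So $b=0$ if $j\ge1$, and in the same way $a=0$. We conclude that $j=0$.
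Dilation invariance then forces $m=0$, so $E$ is $\delta(\rho)$ times a
constant linear combination of $\partial\rho$ and $\bar\partial\rho$. Since
$E$ is closed, it is a multiple of $\delta(\rho)\,d\rho$, the current of
integration over $\HH$.

Thus $\mathcal O_k=0$, and $T'$ is good, unless $k=n+1$. For $k=n+1$, the
dimension of $\mathcal O_k$ is at most that of the space of invariant tensors
$\Phi\in(\g_\C^*)^{\otimes k}$. Each $\Phi$ defines a cycle
\[
CS_\Phi(A_1,\dots,A_k)=\int_\HH\Phi(A_1\wedge dA_2\wedge\dots\wedge dA_k).
\]

We claim that for $\Phi\ne0$ this is not the integral of a gauge invariant
Lagrangian. Let $s_0,\dots,s_{2n}$ be linear coordinates on $\HH$. Let
$\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.
Let $\beta\in C_c^\infty(X)$ equal $1$ near the cube
$[0,1]^{2n+1}\subset\HH$. For $e_1,\dots,e_k\in\g$, take
\[
A_1=\beta\,d\chi(s_0)\,e_1,\qquad
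A_{i+1}=\chi(s_{2i-1})\,d\chi(s_{2i})\,e_{i+1}\quad(1\le i\le n).
\]
Near each point of $\HH$ one of these forms is closed, so every gauge
invariant Lagrangian vanishes on them. But
$CS_\Phi=\pm\Phi(e_1,\dots,e_k)$, which proves the claim.

The map $\Phi\mapsto[CS_\Phi]\in\mathcal O_k$ is therefore injective, and
hence bijective. So $T'-CS_\Phi$ is good for some $\Phi$. Since $T'$ has a
gauge invariant Lagrangian, the claim gives $\Phi=0$.
Proposition~\ref{projective} is proved. \qed

\section{Proof of Lemma \ref{local}}\label{s4}

\subsection{Deformations as forms on projective space}

The operator $D$ is the first BGG operator of the adjoint representation
\cite{C,M2}. We use the following consequence of the BGG construction on
the flat model \cite{CSS,CD}. There are $\g$-equivariant differential
operators $\pi_0$ and $\pi_1$, from $\g$-valued functions on $\HH$ to contact
fields and from $\g$-valued $1$-forms on $\HH$ to fields $h$. They have
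differential right inverses and satisfy
\begin{equation}\label{bgg}
\pi_1d=D\pi_0 .
\end{equation}
We compose them with pull-back from $X$ to $\HH$, and keep the same names.

Let $\widehat\Omega^j$ be the space of Taylor series at $0$ of elements of
$\Omega^j$, and let $\mathcal H$ be the complexified space of formal fields
$h$. The center of $U(\g_\C)$ preserves the weight spaces of these modules,
which are finite dimensional. Let $\mathcal A^j\subset\widehat\Omega^j$ be
the generalized eigenspace for the infinitesimal character of the adjoint
representation. It is a direct summand. The projections onto the
$\mathcal A^j$ commute with $\g$, with $B$ and with $d$.

\begin{lemma}\label{extension}
The operators $\pi_0$ and $\pi_1$ remain surjective on $\mathcal A^0$ and
$\mathcal A^1$. The map $\pi_1:\mathcal A^1\to\mathcal H$ is bijective in all
weights less than $N$.
\end{lemma}

\begin{proof}
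Use the standard weights $\varepsilon_0,\dots,\varepsilon_{n+1}$ of
$\g_\C=\mathfrak{sl}(n+2,\C)$. The coordinates $z_\alpha$ and
$\bar z_\alpha$ have torus weights $\varepsilon_\alpha-\varepsilon_0$ and
$\varepsilon_{n+1}-\varepsilon_\alpha$. The functions $\zeta$, $\bar\zeta$
and $\rho$ have torus weight $\varepsilon_{n+1}-\varepsilon_0$.

Consider an irreducible homogeneous bundle over $\HH$ whose fiber at $0$ has
highest weight $(a\,|\,\lambda_1,\dots,\lambda_n\,|\,b)$. Its formal sections
begin in weight $b-a$. They form the dual of a generalized Verma module,
with infinitesimal character given by the unordered list
\begin{equation}\label{character}
(x,\ \lambda_1+n,\ \dots,\ \lambda_n+1,\ y),\qquad x=a+n+1,\quad y=b .
\end{equation}
For the adjoint representation the list is $\{n+2,n,n-1,\dots,1,-1\}$.
Contact fields have type $(1\,|\,0\,|-1)$. The two summands of $\mathcal H$
have types $(-1\,|\,2,0,\dots,0\,|-1)$ and $(1\,|\,0,\dots,0,-2\,|\,1)$. All
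three have the adjoint character. So $\pi_0$ and $\pi_1$ vanish on the other
generalized eigenspaces, and the first assertion follows.

Filter $\widehat\Omega^1$ by powers of $\rho$, and refine the filtration so
that its quotients are formal sections of irreducible bundles. Only finitely
many quotients contribute to a given weight. The torus weights of the fibers
are sums of three terms: $m(\varepsilon_{n+1}-\varepsilon_0)$ with $m\ge0$,
the weight of one coordinate, and a root or zero. Therefore
\[
\textstyle\sum|\lambda_i|\le3,\qquad|\sum\lambda_i|\le2,\qquad b-a\ge-1 .
\]
Suppose that \eqref{character} is the adjoint list. Note that
$b-a=y-x+n+1$. We distinguish cases according to the $n$ middle entries.
\begin{itemize}
\item If they include both $n+2$ and $-1$, then $\lambda_1=2$ and
$\lambda_n=-2$, which is impossible.
\item If they include neither, then $\{x,y\}=\{n+2,-1\}$. So $b-a$ is $-2$,
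which is impossible, or $N+2$.
\item If they include only $n+2$, then $\{x,y\}=\{-1,j\}$ with $1\le j\le n$,
and $\sum\lambda_i=n+2-j$. So $j=n$, and $b-a$ is $0$ or $N$.
\item If they include only $-1$, then $\{x,y\}=\{n+2,j\}$ with $1\le j\le n$,
and $\sum\lambda_i=-1-j$. So $j=1$, and $b-a$ is $0$ or $N$.
\end{itemize}
The two solutions with $b-a=0$ are the two types in $\mathcal H$. Each occurs
exactly once, with $m=0$: they come from $dz_1$ and the root
$\varepsilon_1-\varepsilon_{n+1}$, and from $d\bar z_n$ and the root
$\varepsilon_0-\varepsilon_n$. Hence $\mathcal A^1$ and $\mathcal H$ have the
same dimension in each weight less than $N$, and the second assertion
follows from the first.
\end{proof}

\begin{lemma}\label{complement}
The complement $\Sigma$ required in case {\rm(ii)} of Lemma~\ref{normal}
exists.
\end{lemma}

\begin{proof}
Treat $x$ and $\bar x$ as independent formal variables. For
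$A=A_i\,dx_i+A_{\bar i}\,d\bar x_i\in\widehat\Omega^1$, put
\[
(IA)(x,\bar x)=\int_0^1x_iA_i(tx,0)\,dt+\int_0^1\bar x_iA_{\bar i}(x,t\bar x)\,dt .
\]
Then $Id\lambda=\lambda-\lambda(0)$. An element $b\in B$ acts on $x$ by a
projective map fixing $0$, with some denominator $1+c\cdot x$. It sends $tx$
to $t'\,b(x)$, where $t'=t(1+c\cdot x)/(1+tc\cdot x)$, and it acts similarly
on $\bar x$. So it carries the path of integration to the corresponding path,
up to parametrization. Thus $I$ commutes with $B$. It also preserves weights.

Let $I'$ be $I$ followed by the projection onto $\mathcal A^0$. Then $dI'$ is
a $B$-equivariant projection of $\mathcal A^1$ onto $d\mathcal A^0$. By
Lemma~\ref{extension} and \eqref{bgg}, it induces a graded $B$-equivariant
projection of $\mathcal V_\C$ onto $\mathcal V'_\C$. Its real part is such a
projection of $\mathcal V$ onto $\mathcal V'$, and we take $\Sigma$ to be the
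kernel.
\end{proof}

\subsection{Construction of the local invariant}

By \eqref{scale}, the integral of $P_k(h,\phi)$ does not depend on $\phi$.
We set $\phi=0$ and write $P_k(h)$. If $k=1$, then $P_k$ is a total derivative
and we take $W=0$. From now on $k\ge2$.

\head{Invariance of the leading term.}
Let $h$ be supported in an open ball $U\subset\HH$, and let
$g\in SU(n+1,1)$ be close to the identity. Near $\overline U$ we have
$g^*\theta_0=e^\psi\theta_0$, where $\psi$ may be taken to have compact
support. The scalar $P(J_0,e^\psi\theta_0)$ vanishes on $U$. Naturality and
\eqref{scale} give
\[
S(h,0)=S(g^*h,\psi)-S(0,\psi)=S(g^*h,0).
\]
Since $g$ acts linearly on $h$, the term of degree $k$ is invariant as well.
Together with \eqref{gauge} and \eqref{bgg}, this shows that
\[
T(A_1,\dots,A_k)=\int_\HH P_k(\pi_1A_1,\dots,\pi_1A_k)\,dV_0
\]
satisfies the hypotheses of Proposition~\ref{projective}. So $T=\int_XL$,
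where $L$ is gauge invariant and equivariant. In the expansion
\eqref{lagrangian}, each $L_m$ commutes with translations, and its value at
$0$ has weight $N-2m$.

\head{Removal of the normal derivatives.}
We now evaluate $L$ on formal arguments in $\mathcal A^1$. By
Lemma~\ref{extension}, this module has no negative weights. Its elements of
weight $0$ are exact, because every constant $h$ is in the image of $D$.
Gauge invariance thus implies that the value of $L_m$ at $0$ involves only
components of positive weight. So this value is zero for $m\ge n+1$. Since
$\mathcal A^1$ is stable under $\n$, the entire Taylor series of $L_m$
vanishes for these $m$.

Let $\Cas_\g$ be the Casimir operator of $\g$, acting on layers of top degree
by Lie derivatives. It does not raise the highest power $m$ in
\eqref{lagrangian}. The coefficient of this highest power is a section of
the line bundle of type $(m-n-1\,|\,0\,|\,n+1-m)$. By \eqref{character},
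$\Cas_\g$ acts on it, in the normalization given by the trace form, by
\[
c_m=m^2+(n+1-m)^2-(n+1)^2=-2m(n+1-m).
\]
Replace $L$ by
\[
\prod_{m=1}^n\bigl(1-c_m^{-1}\Cas_\g\bigr)\,L .
\]
This preserves equivariance, gauge invariance and the integral. On arguments
in $\mathcal A^1$ the new Lagrangian has only the term $m=0$, so it is an
equivariant density on $\HH$.

The value of $L_0$ at $0$ is therefore a $B$-invariant $k$-linear form of
weight $N$ on $\mathcal A^1$. Each argument enters with positive weight and
$k\ge2$, so each enters with weight less than $N$. By Lemma~\ref{extension}
and \eqref{bgg},
\[
L_0(A_1,\dots,A_k)(0)=\ell(\pi_1A_1,\dots,\pi_1A_k),\qquad A_i\in\mathcal A^1,
\]
for a $B$-invariant form $\ell$ of weight $N$ on $\mathcal H$ which vanishes
when one argument is in the image of $D$. We identify $\ell$ with the
corresponding left-invariant differential expression.

\head{Comparison of the integrals.}
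The left-invariant expression $L_0-P_k\circ\pi_1^{\otimes k}$ has zero
integral over $\HH$ for all compactly supported $A_i\in\Omega^1$. The normal
derivatives of $A_1$ along $\HH$ can be prescribed independently. Moving all
tangential derivatives off $A_1$, we find
\[
L_0-P_k\circ\pi_1^{\otimes k}=\sum_aY_a\,b^a,
\]
where the $b^a$ are left-invariant $k$-linear expressions of weight $N-1$.

Restrict this identity to $\mathcal A^1$. There all weights are nonnegative,
so $b^a$ involves only weights less than $N$ in each argument. Hence $b^a$
factors through $\pi_1^{\otimes k}$. Since $\pi_1$ is surjective and commutes
with $\n$, the expression $\ell-P_k$ in the fields $h$ is a total derivative.
Consequently
\[
\int_\HH\operatorname{Re}\ell(h,\dots,h)\,dV_0=\int_\HH P_k(h)\,dV_0
\]
for all compactly supported $h$.

Finally, $\operatorname{Re}\ell(h,\dots,h)$ is a $B$-invariant polynomial of
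degree $k$ and weight $N$ on $\mathcal V/\mathcal V'$. By
Lemmas~\ref{normal} and~\ref{complement}, it equals $W_k$ for a local CR
invariant $W$ of weight $N$ and order at least $k$. This proves
Lemma~\ref{local}, and with it Theorem~\ref{main}. \qed

\end{document}
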